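\documentclass[aps,prb,preprint]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\begin{document}

\title{Complete condensation and ground-state energy of a dense
cloud of indirect excitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ indirect excitons, treated as point bosons, in an
anisotropic harmonic trap. The trap and the interaction are kept fixed as
$N\to\infty$, and the coupling has any strength. We prove that the exact
ground state is completely condensed in the Thomas-Fermi orbital, with a
depleted fraction of at most $N^{-1/6+o(1)}$ in the bulk. We also prove an
expansion of the energy per particle with three explicit terms, of orders
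$N^{1/2}$, $N^{1/4}$ and $N^{1/6}$. The last is the planar form of Foldy's law.
\end{abstract}

\maketitle

\section{Introduction}

An electron in one quantum well and a hole in a neighbouring one can bind into
an indirect exciton. These bosons are light and long-lived, and they carry a
permanent dipole moment. They collect in natural and electrostatic traps,
where degeneracy and spatial coherence have been reported \cite{Butov,High}.

Kavoulakis \cite{K} described such a cloud by bosons with a bilayer Coulomb
repulsion in an anisotropic harmonic potential. He assumed that all particles
share one orbital, took it to be Gaussian, and calculated the energy and the
widths. Later studies used the Thomas-Fermi profile \cite{KLL}, and included
correlations through scattering theory \cite{SZ,LGB} or through Monte Carlo
data and the local-density approximation \cite{Loz}. None of these
approximations establishes that the many-body ground state is condensed.

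Proofs of condensation in a trap are available when the interaction is scaled
down with $N$, in the Gross-Pitaevskii and mean-field limits \cite{LS,LNSS}.
Recent preprints of OpenAI prove condensation, and Bogoliubov's depletion law,
without such a scaling for dilute homogeneous gases in three dimensions with
forces of finite range \cite{OA,OA2}. At high density, Foldy's formula for the
energy of three-dimensional charged bosons was proved in
Refs.\,\cite{LSol,Sol}. Its planar analogue is known from the Bogoliubov
approximation \cite{Apaja,ARM}, but we know of no proof. The model of
Ref.\,\cite{K} falls outside all these theorems. It is planar and
inhomogeneous, its interaction has a Coulomb core and a dipolar tail, and both
its size and its density diverge with $N$.

In the present paper we determine the order parameter of this model, and three
terms of its energy, from the $N$-body Hamiltonian. The energy alone cannot
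decide the question of condensation. The correlation energy per particle grows
like $N^{1/6}$, whereas a phase twist across the cloud costs only $N^{-1/2}$.
We therefore shift particles along random chains of cells and estimate a second
moment. This strategy is that of Ref.\,\cite{OA}, and it goes back to
Refs.\,\cite{BPP,HM,PS}. The main additions here are pointwise bounds on the
density at the healing length, a planar chain estimate that allows the dipolar
tail and gives a rate, and a direct proof of the planar Foldy term. No theorem
of those papers is assumed.

We define the model in Sec.\,II. In Sec.\,III we identify its scales and state
the results. Sections IV and V control the chemical potential and the local
density. We then calculate the energy in Sec.\,VI and the order parameter in
Sec.\,VII. Section VIII deals with observable consequences and limitations,
and Sec.\,IX is a summary.

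\section{The Hamiltonian of the excitons}

For layers a distance $D$ apart, two excitons at distance $r$ repel with
energy $(2e^2/\epsilon)[r^{-1}-(r^2+D^2)^{-1/2}]$. We use this potential
without a cutoff, as Ref.\,\cite{K} does for the anisotropic trap. Let $m$ be
the exciton mass and $\omega,\lambda\omega$ the trap frequencies. With lengths
in units of $D$ and energies in units of $\hbar^2/2mD^2$,
\begin{equation}
H=\sum_{i=1}^N\big(-\Delta_i+U(x_i)\big)+\sum_{i<j}V(x_i-x_j),\qquad
V(x)=\frac q{|x|}-\frac q{\sqrt{1+|x|^2}}.
\end{equation}
Here $x_i\in\mathbb R^2$, $U(x)=\Omega^2[(x^{(1)})^2+\lambda^2(x^{(2)})^2]$,
$\Omega=m\omega D^2/\hbar$ and $q=4me^2D/\epsilon\hbar^2$. The positive numbers
$q,\Omega,\lambda$ are arbitrary and fixed. We write $g=2\pi q$.

The Poisson kernel $P_t(x)=t/[2\pi(t^2+|x|^2)^{3/2}]$ has Fourier transform
$e^{-t|k|}$. For $0\le s<1$ put
\[
V_s=g\int_s^1P_t\,dt .
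\]
Then $V_0=V$ and $\hat V(k)=g(1-e^{-|k|})/|k|$. Also $0\le V_s\le V$,
$\hat V_s>0$ and $V_s(0)\le q/s$.

The normalized ground state $\Psi(X)$, $X=(x_1,\dots,x_N)$, is unique and
positive. Its energy $E_N$ is also the lowest energy when no symmetry is
imposed. Hence, for each $i$,
\begin{equation}
H-E_N\ge-\Delta_i+U(x_i)+\sum_{j\ne i}V(x_i-x_j)-(E_N-E_{N-1}).
\label{remove}
\end{equation}
We write $\E$ for the average with weight $\Psi^2$, and $T=\|\nabla\Psi\|^2$
for the total kinetic energy.

\section{Estimates and exact results}

A rough argument fixes the scales. Dropping the kinetic energy and replacing
$V$ by $g\delta$ gives the density $w/g$, where
\begin{equation}
w=(\mu-U)_+,\qquad \mu=2\Omega\sqrt{q\lambda N},\qquad
\int w=gN,\qquad \int w^2=\tfrac23 g\mu N .
\end{equation}
It fills an ellipse with semi-axes $R_x=\sqrt\mu/\Omega$ and $R_y=R_x/\lambda$.
Thus $N$ is of order $\mu^2$, while the area and the density are of order
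$\mu$. A density wave has comparable kinetic and Coulomb energies when
$k^2\sim\mu/k$. Accordingly we define
\[
\xi=\mu^{-1/3},\qquad M=\mu\xi^2=\xi^{-1},\qquad K=\xi^{-2}=\mu\xi .
\]
These are the healing length, the scale of the particle number in a disc of
that radius, and the associated energy. Bogoliubov theory suggests about one
excited particle per disc, that is, a depleted fraction $1/M\sim N^{-1/6}$ and a
correlation energy of order $K/M=M$ per particle.

These estimates only serve as a guide. What we prove is the following.

\begin{theorem}
Let $p_\lambda=\int_0^{2\pi}(\cos^2t+\lambda^2\sin^2t)^{1/2}dt$ and
$c_F=3\Gamma(\frac23)\Gamma(\frac56)/(8\sqrt\pi)$. As $N\to\infty$,
\begin{equation}
\frac{E_N}N=\frac23\mu-\frac{8p_\lambda}{15\pi^2}\,\Omega\,\mu^{1/2}
-\frac67c_F\,q\,(2\mu)^{1/3}+o(\mu^{1/3}).
\label{energy}
\end{equation}
\end{theorem}

\begin{theorem}
Let $u=(w/gN)^{1/2}$. For fixed $0<\varepsilon<1$ define the bulk
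$\B_\varepsilon=\{w\ge\varepsilon\mu\}$. There is a normalized function
$\Xi\ge0$ of $X'=(x_2,\dots,x_N)$ such that
\begin{equation}
\int_{\B_\varepsilon}dx\int dX'\,|\Psi(x,X')-u(x)\Xi(X')|^2\le N^{-1/6+o(1)}.
\label{bec}
\end{equation}
Moreover, the one-particle density matrix of $\Psi$, normalized to trace one,
differs from $|u\rangle\langle u|$ by $o(1)$ in trace norm.
\end{theorem}

Below, $N$ is large and $c,C$ are positive constants independent of $N$. A
quantity is \emph{negligible} if it is $O(\mu^{-p})$ for every $p$. An event is
\emph{typical} if its complement has negligible probability. We often use the
elementary bound
\begin{equation}
|P_t*f-f|\le Ct\mu^{1/2}\ln(\mu/t)\qquad
\text{if } |f|\le C\mu,\ |\nabla f|\le C\mu^{1/2},\ t\le2.
\label{lip}
\end{equation}

\section{The chemical potential}

Let $\varphi$ be the standard Gaussian probability density, and put
\[
\rho=\varphi*w/g,\qquad \sigma=\sum_i\delta_{x_i},\qquad \nu=\sigma-\rho .
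\]
We use $\ip ff$ for $\int f^2$, and $\ip f{Vf}$ for $\int f\,(V*f)$.
Since $\hat V\hat\varphi^2=g(1-|k|/2)+O(k^2)$ and $\|\nabla w\|^2=O(N)$,
\begin{equation}
E_H:=\int U\rho+\tfrac12\ip\rho{V\rho}
=\tfrac23\mu N-\frac{\ip w{|\nabla|w}}{4g}+O(N).
\label{EH}
\end{equation}
The transform of $(1-|x|^2)_+$ is $4\pi J_2(|k|)/k^2$, and
$\int_0^\infty J_2(t)^2t^{-2}dt=4/(15\pi)$. Therefore
$\ip w{|\nabla|w}=16p_\lambda\mu^2R_x/(15\pi\lambda)$. As
$N=\pi\mu R_x^2/(2g\lambda)$, Eq.\,(\ref{EH}) gives the first two terms of
Eq.\,(\ref{energy}). By convexity
$\|\nabla\sqrt\rho\|^2\le N\|\nabla\sqrt\varphi\|^2$, so a product state shows
that
\begin{equation}
E_N\le E_H+CN .
\label{prod}
\end{equation}

\begin{lemma}
Let $s=\mu^{-1/2}$ and $\kappa=\mu^{1/2}\ln\mu$. Then
$\E\ip\nu{V_s\nu}\le CN\kappa$ and $|E_{N+1}-E_N-\mu|\le C\kappa$.
\end{lemma}

\begin{proof}
For $W=V_s$ or $W=gP_1$ we have $W(0)\le C\kappa$, and
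$|W*\rho-w|\le C\kappa$ by Eq.\,(\ref{lip}). Expanding about $\rho$ gives
\begin{align}
\sum_{i<j}W(x_i-x_j)&=\tfrac13\mu N+\ip w\nu+\tfrac12\ip\nu{W\nu}+O(N\kappa),
\label{pair}\\
\sum_iU(x_i)&=\tfrac13\mu N-\ip w\nu+\sum_i(U(x_i)-\mu)_++O(N).
\label{trap}
\end{align}
Add these with $W=V_s$ and compare with Eq.\,(\ref{prod}). Each of the
nonnegative quantities $T$, $\E\sum(U-\mu)_+$, $\E\sum(V-V_s)$ and
$\E\ip\nu{V_s\nu}$ is then $O(N\kappa)$. So is $\E\ip\nu{P_1\nu}$, because
$g\hat P_1\le2\hat V_s$.

Since $-x\cdot\nabla V=V+gP_1$, the virial theorem reads
$2\E\sum U=2T+\E\sum_{i<j}(V+gP_1)$. Inserting Eqs.\,(\ref{pair}) and
(\ref{trap}) yields $\E\ip w\nu=O(N\kappa)$. Hence
\[
\E\sum_iU=\tfrac13\mu N+O(N\kappa),\qquad
\E\sum_{i<j}V=\tfrac13\mu N+O(N\kappa).
\]
The expectation of Eq.\,(\ref{remove}) now gives
$E_N-E_{N-1}\ge\mu-C\kappa$. Adding to $\Psi$ a particle in the orbital
$\sqrt{\rho/N}$ gives
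\[
E_{N+1}-E_N\le C+N^{-1}\Big(\int U\rho+\E\ip\sigma{V\rho}\Big)\le\mu+C\kappa .
\]
Finally, $\mu$ changes by $O(1/\mu)$ when $N$ changes by one.
\end{proof}

\section{Density on the scale of the healing length}

A thin empty wall could split the cloud while hardly changing its energy. We
exclude such defects everywhere in the bulk. Put $\Phi_s=V_s*\sigma$.

\begin{lemma}
The following events are typical.

(a) $\Phi_{2\xi}\ge w-CK$ everywhere.

(b) Every disc of radius $\xi$ contains at most $CM$ particles.

(c) Every square of side $A\xi$ centred in $\B_\varepsilon$ contains at least
$cM$ particles. Here $A$ and $c$ depend on $\varepsilon$.
\end{lemma}

\subsection{A tail rule, and the proof of (a)}

We use a version of Agmon's argument \cite{Agmon}. Let $H-E_N\ge Q(X)$, let
$f(X)$ be Lipschitz, and let $-Q$ and $|\nabla f|$ be bounded above by powers of
$\mu$. Suppose that for some $\Lambda\ge1$, on a typical event,
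\[
f\ge0\quad\text{implies}\quad |\nabla f|^2\le\Lambda
\ \text{ and }\ Q\ge\mu^{1/4}\Lambda .
\]
Then $f\le1$ is typical. To see this, use
$\ip{G\Psi}{(H-E_N)G\Psi}=\E|\nabla G|^2$, with $G$ rising linearly from 0 at
$f=j/k$ to 1 at $f=(j+1)/k$. Up to negligible terms,
\[
\Pr\big(f\ge(j+1)/k\big)\le k^2\mu^{-1/4}\Pr(f\ge j/k).
\]
Iterate $k$ times, with $k$ fixed but arbitrary. As a first application,
Eq.\,(\ref{remove}) with $f=|x_i|-\mu$ shows that typically all particles lie in
the disc $\mathcal D=\{|z|\le2\mu\}$.

For (a), fix $x$ and add $\lceil M\rceil$ particles in one orbital. Its square is
$P_{2\xi}(\cdot-x)$, smoothly cut off between distances 1 and 2 and then
normalized. Each new particle has kinetic energy at most $CK$ and trap energy
at most $U(x)+C$. It creates a potential bounded by
\[
(1+C\xi)P_{2\xi}*V\le(1+C'\xi)V_{2\xi},
\]
centred at $x$. In particular, its interaction with the other new particles is
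at most $CM/\xi=CK$. Lemma 1 therefore gives
\[
H-E_N\ge Q:=\lceil M\rceil\big[\mu-U(x)-(1+C\xi)\Phi_{2\xi}(x)-CK\big].
\]
Take $f=(w(x)-\Phi_{2\xi}(x))/K-C_0$ with $C_0$ large. If $f\ge0$, then
$\Phi_{2\xi}(x)\le\mu$ and $Q\ge MK$. Also $|\nabla f|^2\le CK$, because
$|\nabla V_{2\xi}|^2\le C\xi^{-3}V_{2\xi}$. The tail rule applies. A union bound
over a grid of spacing $\mu^{-10}$ in the ellipse proves (a), which is trivial
outside the ellipse.

\subsection{A selection rule, and the proof of (b)}

Define
\[
\theta(x)=(1+|x|^2/\xi^2)^{-3/2}=2\pi\xi^2P_\xi(x),\qquad
n=\theta*\sigma,\qquad h=\Phi_\xi-w+C_1K .
\]
The difference $\Phi_\xi-\Phi_{2\xi}$ lies between two positive multiples of
$n/\xi$. For large $C_1$, (a) thus gives
\begin{equation}
h\ge K+cn/\xi .
\label{hn}
\end{equation}
Equation (\ref{remove}) and Lemma 1 give $H-E_N\ge h(x_i)-CK$ for each $i$. We
wish to apply this to particles near the worst point of the configuration.

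Let $f_z(X)$, $z\in\mathcal D$, have Lipschitz constants in $z$ and $X$ bounded
by powers of $\mu$, and suppose that typically $\sup_z|\nabla_Xf_z|^2\le CM$.
With $\beta=\mu^{1/10}$ put
\[
\pi_z=\frac{e^{\beta f_z}}{\int_{\mathcal D}e^{\beta f_{z'}}dz'},\qquad
p_{iz}=\pi_z\frac{\theta(z-x_i)}{n(z)},\qquad
\bar h(z)=\sum_i\frac{\theta(z-x_i)}{n(z)}\,h(x_i).
\]
We have $\sum_i\int p_{iz}\,dz=1$. Since $|\nabla\ln\theta|\le C/\xi$,
\[
\sum_i\int|\nabla_X\sqrt{p_{iz}}|^2dz\le CK+\beta^2\sup_z|\nabla_Xf_z|^2 .
\]
The IMS localization formula gives
\[
H-E_N\ge\int\pi_z\bar h(z)\,dz-CK-\beta^2\sup_z|\nabla_Xf_z|^2 .
\]
Typically $\bar h\ge0$ and the last term is $o(K)$. Call $z$ \emph{nearly
maximal} if $f_z\ge\max f-1$. Such points carry all but a negligible part of
$\pi$. The tail rule, applied to $\max f-t$, therefore gives the following
selection rule with a sufficiently large constant $C_2$:

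\emph{If, on a typical event, $\max f\ge t$ implies $\bar h(z)\ge C_2K$ at all
nearly maximal $z$, then typically $\max f\le t+1$.}

For (b), take $f_z=(n(z)/M)^{1/2}$, which satisfies
$|\nabla_Xf_z|^2\le CK/M=CM$. The maximum $n_*$ of $n$ lies in the convex hull
of the particles, hence typically in $\mathcal D$. If $\max f\ge2$, a nearly
maximal $z$ has $n(z)\ge n_*/4$. Each disc of radius $\xi$ holds at most $Cn_*$
particles, so those farther than $B\xi$ from $z$ contribute at most $Cn_*/B$ to
$n(z)$. For a large constant $B$, at least half of $n(z)$ comes from particles
within $B\xi$. These have $n(x_i)\ge cn_*$. By Eq.\,(\ref{hn}),
$\bar h(z)\ge cK(\max f)^2$, and the selection rule gives $n_*\le CM$.

This proves (b). It also gives $P_t*\sigma\le C\mu$ for $t\ge\xi$, and
$h\le C\mu$.

\subsection{Proof of (c)}

We work on the events (a) and (b). The preceding tail estimate shows that
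\begin{equation}
n(z)\ge cM\ \Longrightarrow\
\text{half of $n(z)$ comes from particles within $C\xi$ of $z$}.
\label{half}
\end{equation}
On $\B_{\varepsilon/4}$ we have $\int_\xi^1P_t*\sigma\,dt\ge c\mu$. The range
$t<t_0$ contributes at most $Ct_0\mu$, and $P_t\le t^{-2}P_1$ for $t\le1$. Hence
$P_1*\sigma\ge c\mu$ there, and likewise $P_t*\sigma\ge c\mu$ for $1\le t\le2$.
Since $P_s*V_\xi=g\int_{\xi+s}^{1+s}P_t\,dt$, we obtain
\begin{equation}
g\int_\xi^{\xi+s}P_t*\sigma\,dt\ge c_1\mu s+\Phi_\xi-P_s*\Phi_\xi
\qquad\text{on }\B_{\varepsilon/4},\quad 0<s\le1 .
\label{poisson}
\end{equation}

We first show that $h\le CK$ on $\B_{\varepsilon/2}$. Let
$w_*=C_3(\varepsilon\mu/2-w)_+$, with $C_3$ so large that $h-w_*\le0$ outside
$\B_{\varepsilon/4}$. Take
\[
f_z=\frac{h(z)-w_*(z)}{\delta K},\qquad \delta=\min(c_1,1)/4 .
\]
The bound $|\nabla V_\xi|^2\le C\xi^{-4}\theta$ gives
$|\nabla_Xf_z|^2\le Cn(z)\le CM$. As $\max(h-w_*)\ge K$, every nearly maximal
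$z$ lies in $\B_{\varepsilon/4}$. At such a point
$h-w_*\ge P_\xi*(h-w_*)-\delta K$. By Eq.\,(\ref{lip}),
$\Phi_\xi-P_\xi*\Phi_\xi\ge-2\delta K$ there. Equation (\ref{poisson}) with
$s=\xi$ then gives $n(z)\ge cM$.

By (b), the second derivatives of $\Phi_\xi$ are bounded by $C\mu/\xi$. For
$|x_i-z|\le C\xi$, the positivity of $h$ therefore gives
\[
h(z)\le h(z)+h(2x_i-z)\le2h(x_i)+CK .
\]
Together with Eq.\,(\ref{half}) this shows that $\bar h(z)\ge h(z)/4-CK$. Since
$h(z)\ge\delta K(\max f-1)$, the selection rule bounds $\max f$ by a constant.
Thus typically $0\le h\le CK$ on $\B_{\varepsilon/2}$.

Now let $z\in\B_\varepsilon$ and $s=A'\xi$. The point $z$ is at distance at least
$c\sqrt\mu$ from the complement of $\B_{\varepsilon/2}$. For large $\mu$ it
follows that $\Phi_\xi(z)-P_s*\Phi_\xi(z)\ge-CK$, with $C$ independent of $A'$.
Choose $A'$ so that the right side of Eq.\,(\ref{poisson}) exceeds $K$. Since
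$P_t\le(t/\xi)P_\xi$ for $t\ge\xi$, we get $n(z)\ge cM$. Equation (\ref{half})
proves (c). \qed

\section{Calculation of the energy}

Define the Bogoliubov energy density
\begin{equation}
e(w)=\frac12\int\frac{d^2k}{(2\pi)^2}
\Big[\sqrt{k^4+2w|k|}-k^2-\frac w{|k|}\Big]=-\frac{c_F}{4\pi}(2w)^{4/3}.
\label{bog}
\end{equation}
The constant comes from the analytically continued beta integral
$\int_0^\infty[t^{3/2}\sqrt{1+t^3}-t^3-\frac12]\,dt
=\frac13B(\frac56,-\frac43)=-c_F$. Integration over the ellipse gives
$\int e(w)\,dx=-\frac67c_Fq(2\mu)^{1/3}N$. Theorem 1 is therefore the statement
\begin{equation}
E_N=E_H+\int e(w)\,dx+o(NM).
\label{goal}
\end{equation}

\subsection{Removal of the Coulomb singularity}

Since $g\rho\ge\varphi*(\mu-U)=\mu-U-C$, expansion about $\rho$ gives
\[
E_N\ge E_H-CN+\E\ip{V*\rho-g\rho}\nu+\mathcal F,\qquad
\mathcal F=T+\tfrac12\E\ip\nu{V\nu}' .
\]
The prime omits the self-interaction of each particle. We have
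$\int|\hat V-g|^2|\hat\rho|^2/\hat V_s\le C\|\nabla w\|^2\le CN$, with $s$ as in
Lemma 1. By the Schwarz inequality the term linear in $\nu$ is
$O(N\sqrt\kappa)=o(NM)$. Thus
\begin{equation}
E_N\ge E_H+\mathcal F-o(NM).
\label{EF}
\end{equation}

For any vector fields $F_i(X)$ and any $a>0$, completing a square gives
\begin{equation}
aT+\E\sum_i\dv_iF_i+a^{-1}\E\sum_i|F_i|^2\ge0 .
\label{square}
\end{equation}
Fix $0<\eta\le1/4$ and $\Lambda\ge1$, and put
\[
b=\Lambda/\xi,\qquad Z(x)=e^{-b|x|}x/|x|,\qquad y=V-q\dv Z .
\]
The function $y$ is continuous, with $y(0)\le2qb$ and
$\hat y=\hat V-gk^2(k^2+b^2)^{-3/2}$. Treating $|k|\le b/2$ and $|k|>b/2$
separately, one finds, with constants independent of $\Lambda$,
\begin{equation}
\frac{cb^2}{(|k|+b)^3}\le\hat y\le\min\Big(\frac g{|k|},\frac{Cb^2}{|k|^3}\Big),
\qquad |\hat Z|^2=\frac{4\pi^2k^2}{(k^2+b^2)^3}\le Cb^{-3}\hat y .
\label{y}
\end{equation}

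Let $1_i$ indicate that the particles other than $i$ obey Lemma 2(b), and set
$F_i=\frac q2\,1_i\sum_{j\ne i}Z(x_i-x_j)$. Then $|F_i|\le CM$ for every value of
$x_i$. As $|\dv Z*\rho|\le C$, $\dv Z\ge-b$, and (b) is typical,
\[
\tfrac12\E\ip\nu{V\nu}'\ge\tfrac12\E\ip\nu{y\nu}-\tfrac12Ny(0)
+\E\sum_i\dv_iF_i-CN .
\]
Translating $x_i$ by a vector $z$ gives
\[
\|F_i\Psi\|\le\|F_i(x_i+z)\Psi\|+CM|z|\,\|\nabla_i\Psi\| .
\]
Square this and average over $|z|\le c\eta\xi$. If some $1_i=1$, each point is
within $\xi$ of at most $CM$ particles. Restoring the bounded term $j=i$
therefore gives
\[
\eta^{-1}\E\sum_i|F_i|^2\le\eta T+C_\eta\big(\mu\,\E\|Z*\sigma\|^2+N\big).
\]
Here $\mu\|Z*\rho\|^2\le CN$, and
$\mu\|Z*\nu\|^2\le C\Lambda^{-3}\ip\nu{y\nu}$ by Eq.\,(\ref{y}). Using
Eq.\,(\ref{square}) with $a=\eta$, we obtain
\begin{equation}
\mathcal F\ge(1-2\eta)T+\tfrac12(1-\zeta)\E\ip\nu{y\nu}-\tfrac12Ny(0)-C_\eta N,
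\qquad \zeta=C_\eta\Lambda^{-3}.
\label{step1}
\end{equation}
Take $\Lambda$ so large that $\zeta\le1/2$. Equations (\ref{prod}), (\ref{EF})
and (\ref{step1}) imply
\begin{equation}
T+\E\ip\nu{y\nu}\le CNM,\qquad \E\|\nu_<\|^2\le CNM^2 .
\label{apriori}
\end{equation}
Here $\nu_<$ is the part of $\nu$ with wave numbers below any fixed multiple of
$1/\xi$.

\subsection{Lower bound}

Put $a=1-2\eta$ and $y_1=(1-\zeta)y$, and fix $\delta>0$. Choose finitely many
real radial functions $G_j$ such that $\hat G_j$ is a fixed smooth function of
$\xi k$, supported in a shell $k_j\le|k|\le(1+\delta)k_j$. We require
$\sum_j\hat G_j^2\le1$, with equality for $\delta\le\xi|k|\le1/\delta$. Let
\[
B_j=\nabla\Delta^{-1}G_j,\qquad \nu_j=G_j*\nu,
\]
and let $\bar y_j$ be the minimum of $\hat y_1$ on the shell. Where $w(z)>0$
define $\alpha_j(z)\ge0$ by
\begin{equation}
\alpha_j+\frac{w\,\alpha_j^2}{agk_j^2}=\tfrac12\bar y_j ,
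\label{ric}
\end{equation}
and put $\alpha_j=0$ elsewhere. Then $\alpha_j\le C\xi$.

To switch off regions with large density fluctuations, define
\[
\mathcal N_{jl}(z,z')=\int B_j(x-z)\cdot B_l(x-z')\,\nu(dx),\qquad
\mathfrak b(z)=\frac1M\sum_{j,l}\int|\mathcal N_{jl}(z,z')|\,dz' .
\]
Let $\Theta(z)$ equal 1 for $\mathfrak b(z)\le M^{-1/4}$, equal 0 for
$\mathfrak b(z)\ge2M^{-1/4}$, and be linear in $\mathfrak b$ in between.
Products of translates of the $B_j$ contain only wave numbers below $C/\xi$,
and $\|B_j\|_1\le C\xi$. Minkowski's inequality and Eq.\,(\ref{apriori}) give
\[
\E\|\mathfrak b\|^2\le CM^{-2}\xi^4\,\E\|\nu_<\|^2\le C\mu/M .
\]
The set $\{\Theta<1\}$ thus has expected area at most $C\mu M^{-1/2}$. Also
$|\nabla_{x_i}\mathfrak b|\le C$, so $|\nabla_{x_i}\Theta|\le CM^{1/4}$.

We use Eq.\,(\ref{square}) with $F_i=F(x_i)$, where
\[
F=\sum_jB_j*f_j,\qquad f_j=\Theta\alpha_j\nu_j,\qquad \E\|f_j\|^2\le CN .
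\]
The field $F_i$ depends on $x_i$ through its argument, through $\nu_j$ and
through $\Theta$. Correspondingly, $\sum_i\dv_iF_i$ is the sum over $j$ of
\[
\ip{f_j}{G_j*\sigma}+\int\Theta\alpha_j\,(B_j\cdot\nabla G_j)*\sigma
+\sum_i\int\alpha_j\nu_j\,B_j(x_i-z)\cdot\nabla_{x_i}\Theta\,dz .
\]
All three terms are bounded by powers of $\mu$, so we may assume Lemma 2(b).
In the first, $G_j*\rho$ is negligible. In the second, replacing $\Theta$ by 1
costs $C\mu M$ per unit area of $\{\Theta<1\}$, hence $O(NM^{1/2})$. Replacing
$\sigma$ by $\rho$ then costs
$C\xi^{-1}\mu^{1/2}\E\|\nu_<\|=O(NM^{1/2})$. The third term is at most
$C\mu M^{5/4}$ per unit area of $\{\Theta<1\}$, hence $O(NM^{3/4})$. Since
$\int B_j\cdot\nabla G_j=-\|G_j\|^2$,
\begin{equation}
\E\sum_i\dv_iF_i=\sum_j\E\int\Theta\alpha_j\nu_j^2
-\sum_j\|G_j\|^2\int\frac{w\alpha_j}g+o(NM).
\label{div}
\end{equation}

Next,
\[
\sum_i|F_i|^2=\int\rho|F|^2
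+\sum_{j,l}\iint f_j(z)f_l(z')\,\mathcal N_{jl}(z,z')\,dz\,dz' .
\]
By the Schur test and the definition of $\Theta$, the last sum is at most
$2M^{3/4}\sum_j\|f_j\|^2$. In the first term we use
$|\sqrt{\rho(x)}-\sqrt{w(z)/g}|\le C\mu^{1/4}(1+|x-z|)^{1/2}$. It shows that
$\sqrt\rho\,F$ differs from $\sum_jB_j*(\sqrt{w/g}\,f_j)$ by at most
$C\mu^{1/4}\xi\sum_j\|f_j\|$ in $L^2$. The Schwarz inequality in Fourier space,
with $\sum_j\hat G_j^2\le1$, then gives
\begin{equation}
\E\sum_i|F_i|^2\le\sum_j\E\int\frac{w}{gk_j^2}f_j^2+o(NM).
\label{quad}
\end{equation}

Insert Eqs.\,(\ref{div}) and (\ref{quad}) in Eq.\,(\ref{square}), and use
$\ip\nu{y_1\nu}\ge\sum_j\bar y_j\|\nu_j\|^2$. By Eq.\,(\ref{ric}) the total
coefficient of $\nu_j^2$ is nonnegative. Hence
\[
aT+\tfrac12\E\ip\nu{y_1\nu}\ge\sum_j\|G_j\|^2\int\frac{w\alpha_j}g-o(NM).
\]
Subtract $\frac12Ny_1(0)$ from both sides. The right side becomes a Riemann sum
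for
\[
\frac12\iint\frac{dx\,d^2k}{(2\pi)^2}
\Big[\sqrt{a^2k^4+2ak^2w\hat y_1/g}-ak^2-w\hat y_1/g\Big].
\]
Its error, divided by $NM$, vanishes as $N\to\infty$ and then $\delta\to0$.
Indeed $\xi^{-1}\hat y(p/\xi)$ converges locally uniformly for $p\ne0$, and
Eq.\,(\ref{y}) gives an integrable majorant. The integrand decreases with
$\hat y_1$, and $\hat y_1\le g/|k|$. The integral is therefore at least
$a^{-1/3}\int e(w)$. Equation (\ref{step1}) now gives
\[
\mathcal F\ge(1-2\eta)^{-1/3}\int e(w)-q\zeta\Lambda NM-o(NM).
\]
Letting $\Lambda\to\infty$ and then $\eta\to0$ proves the lower bound in
Eq.\,(\ref{goal}).

\subsection{Upper bound}

We use a Gaussian state in Fock space built from coherent states, in the manner
of Ref.\,\cite{Sol}. Let $\psi_{zk}(x)=e^{ikx}\sqrt{\varphi(x-z)}$ and
\[
\Op(f)=(2\pi)^{-2}\iint f(z,k)\,|\psi_{zk}\rangle\langle\psi_{zk}|\,dz\,dk .
\]
Let $0<S\le1$ be a fixed smooth function of $(z/\sqrt\mu,\xi k)$, even in $k$,
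with $1-S$ compactly supported in $\{w>0,\ k\ne0\}$. The operator Jensen
inequality gives $\Op(1/S)\ge\Op(S)^{-1}$. Hence there is a Gaussian state whose
two quadratures have covariances $\frac12\Op(S)$ and $\frac12\Op(1/S)$. Its
normal and anomalous density matrices are
\[
\tilde\gamma=\tfrac14\Op(S+S^{-1}-2),\qquad
\tilde\alpha=\tfrac14\Op(S-S^{-1}).
\]
Displace it by $\sqrt{\rho_0}$, where $\rho_0(x)=\rho(x)-\tilde\gamma(x,x)$.
Because $\xi^{-2}\ll\mu$, the function $\rho_0$ is the convolution of $\varphi$
with a nonnegative function. Thus $\rho_0\ge0$ and
$\|\nabla\sqrt{\rho_0}\|^2\le CN$. By Wick's rule the energy is
\[
E_H+O(N)+\operatorname{Tr}(-\Delta\tilde\gamma)
+\iint V(x-x')\Big[\sqrt{\rho_0(x)\rho_0(x')}\,(\tilde\gamma+\tilde\alpha)
+\tfrac12(\tilde\gamma^2+\tilde\alpha^2)\Big].
\]
Both kernels are $O(\xi^{-2})$ and decay rapidly in $|x-x'|/\xi$. They also have
Gaussian decay away from the bulk. Their squares thus contribute
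$O(\mu\xi^{-3})=O(N)$. In the other term $V=q/|x-x'|+O(1)$, and
$\rho_0=(1+o(1))w(z)/g$ near the centre $z$ of a coherent state. By dominated
convergence the energy is
\[
E_H+\iint\frac{dz\,d^2k}{(2\pi)^2}
\Big[\frac{k^2}4(S+S^{-1}-2)+\frac w{2|k|}(S-1)\Big]+o(NM).
\]
The integral tends to $\int e(w)$ as $S$ approaches $(1+2w/|k|^3)^{-1/2}$.

The particle number $N'$ in this state has mean $N$ and variance $O(N)$. Since
$\mu$ increases with $N$, summing Lemma 1 gives
\[
E_{N'}\ge E_N+\mu(N'-N)-C|N'-N|(N+N')^{1/3}.
\]
The energy of the state is therefore at least $E_N-CN^{5/6}$. This completes
the proof of Theorem 1. \qed

\section{Calculation of the order parameter}

Tile the plane with square cells of side $\ell=A\xi$, with $A$ taken from
Lemma 2(c) for $\B_{\varepsilon/2}$. A \emph{domino} is a union of two adjacent
cells. We shall show that, after a particle is removed, the remaining ones
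carry almost no information about the cell it came from.

\subsection{Reduction to weakly coupled particles}

Put $L=(\ln\mu)^{3/5}$ and $\tau=\xi^2/L$. Consider the stationary Feynman-Kac
paths $\omega_i(t)$, $|t|\le\tau$. Their law is Wiener measure with generator
$\Delta$ and Lebesgue initial measure, weighted by
\[
\Psi(\omega(-\tau))\,\Psi(\omega(\tau))
\exp\Big[2\tau E_N-\int_{-\tau}^\tau\Big(\sum U+\sum V\Big)dt\Big].
\]
The positions at each time have law $\Psi^2$. Write $x_i=\omega_i(0)$, and let
$\chi(t)=1-|t|/\tau$.

\begin{lemma}
Typically, for all $i\ne j$ and all $|z|\le6\ell$,
\[
\sup_t|\omega_i(t)-x_i|\le L\sqrt\tau,\qquad
I(z):=\int_{-\tau}^\tau\frac{dt}{|\omega_i(t)-\omega_j(t)+z\chi(t)|}
\le4L\sqrt\tau .
\]
\end{lemma}

\begin{proof}
The real part of $e^{k\cdot x_i}He^{-k\cdot x_i}$ is $H-k^2$. Hence
$\E e^{k\cdot(\omega_i(t)-\omega_i(s))}\le e^{k^2|t-s|}$. By dyadic chaining, the
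first bound fails with probability at most $CNe^{-cL^2}$, which is negligible.

If $H-E_N\ge Q_t(X)-\Lambda$ for all $t$, the Feynman-Kac formula gives
$\E\exp\int Q_t(\omega(t))\,dt\le e^{2\tau\Lambda}$. Let $1_*$ indicate that
Lemma 2(a) fails. Equation (\ref{remove}) gives
\[
H-E_N\ge-\Delta_i-CK-2\mu1_* .
\]
Combine this with the planar hydrogen bound $-\Delta\ge k/|x|-k^2$, where
$k=L/\sqrt\tau$. We obtain
\[
\E\exp\Big[kI(z)-2\mu\int1_*\,dt\Big]\le Ce^{2L^2}.
\]
By stationarity, $2\mu\int1_*\,dt\le1$ is typical. So $I(z)\le3L\sqrt\tau$ is
typical, simultaneously on any grid with polynomially many points.

To pass to all $z$, use $H-E_N\ge|x_i-x_j+z\chi(t)|^{-3/2}-C\mu$. The time
integral of this singular function therefore has $L^p$ norm at most $C_p\mu$ for
every $p$. The inequality
\[
\big||x|^{-1}-|x'|^{-1}\big|\le|x-x'|^{1/2}\big(|x|^{-3/2}+|x'|^{-3/2}\big)
\]
gives $\|I(z)-I(z')\|_p\le C_p\mu|z-z'|^{1/2}$. By Kolmogorov's criterion, $I$ is
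typically H\"older continuous on dyadic points, with exponent $1/4$ and constant
$\mu^2$. This extends the bound from a fine grid to all dyadic $z$. Fatou's
lemma extends it to the rest.
\end{proof}

Let each particle choose independently and uniformly one of the four dominoes
that contain its cell. Call this domino its \emph{type} $e_i$. We condition on
the \emph{data}, which are all the types and all the paths
$\omega_i(t)-\chi(t)x_i$. Under Wiener measure such a path is determined by
$\omega_i(\pm\tau)$ and two bridges independent of $x_i$. The conditional density
of $X$ on $\prod_ie_i$ is therefore $p\propto e^{-W}$, where
\[
W=\sum_i\frac{|x_i-c_i|^2}{2\tau}
+\int_{-\tau}^\tau\Big(\sum_iU(\omega_i)+\sum_{i<j}V(\omega_i-\omega_j)\Big)dt,
\qquad c_i=\frac{\omega_i(-\tau)+\omega_i(\tau)}2 .
\]
Changing $x_i$ by $z$ changes $\omega_i$ by $z\chi$.

Let $d(e,e')$ be the distance between the centres of two dominoes, in units of
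$\ell$. Typical data have the following properties, uniformly on $\prod_ie_i$,
for types contained in $\B_{\varepsilon/2}$.

(i) Each type has at least $cM$ particles.

(ii) Changing one coordinate changes $p$ by a factor of at most
$\Gamma_*=\exp(CL^{3/2})=\mu^{o(1)}$.

(iii) A mixed second difference of $W$ in $x_i$ and $x_j$ is at most
\[
J(e_i,e_j):=C\xi L^2\big(1+d(e_i,e_j)\big)^{-3}.
\]

Property (i) follows from Lemma 2(c) and a binomial tail bound. For the others,
Lemma 3 shows that each path stays within $C\xi\sqrt L$ of its domino, for every
choice of $X$. The Gaussian term thus changes by at most
$C\ell\xi\sqrt L/\tau\le CL^{3/2}$, and the trap term by $o(1)$. By Lemma 2(b), at
most $CML$ particles have $d(e_i,e_j)\le C\sqrt L$. Each contributes at most
$C\xi\sqrt L$ by Lemma 3, which makes $CL^{3/2}$ in total. The more distant
particles contribute at most
\[
C\tau\ell\mu\int_{|x|>\xi}|\nabla V|\le C(\ln\mu)/L\le CL^{3/2}.
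\]
This proves (ii). For (iii), use Lemma 3 for the near pairs and
$|\nabla^2V|\le C|x|^{-3}$ for the distant ones.

By (ii), given all other coordinates, a particle lies in a prescribed half of
its domino with probability at least $1/(2\Gamma_*)$. Up to negligible
$p$-probability, each half of each such domino therefore holds at least
$m_0:=cM/(4\Gamma_*)$ particles of its type.

\subsection{Shifting particles along a chain}

Fix typical data. A \emph{chain} $\gamma$ is a self-avoiding sequence
$v_0,\dots,v_l$ of adjacent cells in $\B_{\varepsilon/2}$. We identify it with
its directed dominoes $v_{k-1}\cup v_k$. For $e\in\gamma$, let $n_e(X)$ count the
particles of type $e$ in the first cell of $e$.

For each $k$, choose uniformly a particle $i_k$ of type $v_{k-1}\cup v_k$ that
lies in $v_{k-1}$. For $k<l$, move $i_k$ to the old position of $i_{k+1}$. Move
$i_l$ to a uniform point of $v_l$. If labels are ignored, this only transfers
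one particle from $v_0$ to $v_l$.

The shift turns a density $f$ into
\begin{equation}
(\mathcal M_\gamma f)(X)=\prod_{e\in\gamma}\frac1{n_e(X)+1}
\sum_{i_1,\dots,i_l}\int_{v_0}\frac{dz}{\ell^2}\,f(SX).
\label{move}
\end{equation}
Here $i_k$ runs over the particles of type $v_{k-1}\cup v_k$ that lie in $v_k$.
The map $S$ undoes the shift: it puts $i_1$ at $z$ and $i_{k+1}$ at $x_{i_k}$.
The change of variables is a permutation of coordinates, so there is no
Jacobian. Configurations that admit no shift are discarded, and thus
$\int\mathcal M_\gamma f\le\int f$ for $f\ge0$.

Let $p_\gamma$ be $\mathcal M_\gamma p$ restricted to configurations with
$n_e+1\ge m_0$ for all $e\in\gamma$. Then $1-\int p_\gamma$ is negligible.

\begin{lemma}
For any two chains,
\[
\int\frac{p_\gamma\,p_{\gamma'}}p\le
\exp\Big[\eta_*\sum_{e\in\gamma,\,e'\in\gamma'}\big(1+d(e,e')\big)^{-3}\Big],
\qquad \eta_*=\mu^{-1/3+o(1)} .
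\]
\end{lemma}

\begin{proof}
Expand both factors by Eq.\,(\ref{move}), with maps $S$ and $S'$. Let $s$ be the
number of dominoes shared by the chains, in either direction. For a given term,
let $\mathcal C$ be the set of shared dominoes on which both sums select the same
particle. Deleting $\mathcal C$ cuts $\gamma'$ into shorter chains. Let
$S^\sharp$ undo the shifts along these pieces, using the particles selected for
$\gamma'$ and a fresh uniform starting point after each cut.

The configurations $S'X$ and $S^\sharp X$ differ in at most $2|\mathcal C|$
coordinates. The maps $S$ and $S^\sharp$ involve disjoint sets of particles.
Properties (ii) and (iii) give
\[
\frac{p(SX)\,p(S'X)}{p(X)}\le\Gamma_*^{2|\mathcal C|}\,e^{\Sigma}\,p(S^\sharp SX),
\qquad \Sigma=\sum_{e\in\gamma,\,e'\in\gamma'}J(e,e').
\]
Let $\mathcal M_{\gamma'\setminus\mathcal C}$ be the product of the operators for
the pieces. The particles used by $S^\sharp$ have not been moved by $S$. So
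$p(S^\sharp SX)$, averaged over the starting points, is a term of
$\mathcal M_\gamma\mathcal M_{\gamma'\setminus\mathcal C}\,p$. For fixed
$\mathcal C$, distinct selections give distinct terms.

It remains to compare the weights belonging to $\gamma'$. On $\mathcal C$ each is
at most $1/m_0$. On the other shared dominoes $n_e(SX)\le n_e(X)+1$, which costs
at most a factor $1+1/m_0$ each. The remaining weights agree. Therefore
\[
\frac{p_\gamma p_{\gamma'}}p\le e^\Sigma\Big(1+\frac1{m_0}\Big)^s
\sum_{\mathcal C}\Big(\frac{\Gamma_*^2}{m_0}\Big)^{|\mathcal C|}
\mathcal M_\gamma\mathcal M_{\gamma'\setminus\mathcal C}\,p .
\]
The integral of the right side is at most $\exp(\Sigma+2s\Gamma_*^2/m_0)$. Both
$\xi L^2$ and $\Gamma_*^2/m_0$ are $\mu^{-1/3+o(1)}$.
\end{proof}

\subsection{Random chains}

Take distinct cells $v,v'$ that meet $\B_\varepsilon$. We need random chains
between them that rarely come close to each other. We use a pinned version of
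the multiscale paths of Refs.\,\cite{BPP,HM}.

Measure lengths in units of $\ell$, and let $t\in[0,d_0]$ parametrize the
segment between the two centres. Put $j_*=\lceil\log_2\mu\rceil$ and
$d_j=2^{-j}d_0$. For $1\le j\le j_*$, let $Y_j$ be piecewise linear with nodes
at the multiples of $d_j$. It vanishes at both ends. Its other nodal values are
independent and uniform in $[-d_j/j_*,d_j/j_*]$. The transverse displacement
$Y=\sum_jY_j$ is 2-Lipschitz, and $|Y|\le d_0/j_*$. Let $\gamma$ be a chain from
$v$ to $v'$ within a bounded distance of its graph. Since $\B_\varepsilon$ is
convex, $\gamma$ lies in $\B_{\varepsilon/2}$.

For two independent copies, the Lipschitz bound gives
\[
\sum_{e\in\gamma,\,e'\in\gamma'}\big(1+d(e,e')\big)^{-3}
\le C\sum_{t=0}^{\lfloor d_0\rfloor}a_t,\qquad
a_t=\big(1+|Y(t)-Y'(t)|\big)^{-2}.
\]
Let $\mathcal H_t$ be generated by $Y'$ and, at each level $j$, by the nodal
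values of $Y_j$ before $t+d_j$. It determines $a_t$. Suppose
$r=\min(s-t,d_0-s)\ge4$, and choose $j$ with $r/4<d_j\le r/2$. The level-$j$ node
nearest to $s$ is interior and independent of $\mathcal H_t$, and it enters
$Y(s)$ with weight at least $1/2$. The conditional density of $Y(s)$ is thus at
most $Cj_*/r$. Hence
\[
\E\Big[\sum_{s\ge t}a_s\,\Big|\,\mathcal H_t\Big]\le Cj_*^2 .
\]
Ordering the times, as in Khas'minskii's lemma \cite{Khas}, gives
$\E(\sum_ta_t)^k\le k!\,(Cj_*^2)^k$.

Let $\bar p$ be the average of $p_\gamma$ over the random chain. By Lemma 4,
$\int\bar p^2/p\le(1-C\eta_*j_*^2)^{-1}$. Consequently
\begin{equation}
\|\sqrt{\bar p}-\sqrt p\|^2\le\int\frac{(\bar p-p)^2}p\le\mu^{-1/3+o(1)}.
\label{hell}
\end{equation}

The left side is a squared Hellinger distance. Such a distance does not
increase when the same random operation is applied to both measures. Let
$\mathcal P$ be the law of the unlabelled positions in the ground state. Let
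$\mathcal R_v$ remove a uniformly chosen particle from $v$, discarding
configurations in which $v$ is empty. Let $\mathcal A_v$ add a uniform point in
$v$.

Average Eq.\,(\ref{hell}) over the data and forget the labels. The types were
assigned symmetrically within each cell, so the point that disappears from $v$
is uniformly chosen. Thus $\mathcal A_{v'}\mathcal R_v\mathcal P\approx\mathcal P$,
where $\approx$ means a squared Hellinger distance of at most
$\mu^{-1/3+o(1)}$, uniformly in the cells. Operations in different cells
commute. With a third cell $v''$ we obtain
\begin{equation}
\mathcal R_{v'}\mathcal P\approx
\mathcal R_{v'}\mathcal A_{v''}\mathcal R_v\mathcal P
=\mathcal R_v\mathcal A_{v''}\mathcal R_{v'}\mathcal P
\approx\mathcal R_v\mathcal P .
\label{palm}
\end{equation}

\subsection{Proof of Theorem 2}

Sums over $v$ now run over the cells that meet $\B_\varepsilon$. Let $N_v$ be the
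number of particles in $v$, and $\bar N_v=\int_v\rho\ge cM$. We first show that
\begin{equation}
\sum_v\E(N_v-\bar N_v)^2\le CN .
\label{var}
\end{equation}
Write the indicator of $v$ as $\phi_v+f_v$, where $\phi_v$ is a fixed smooth bump
of integral $\ell^2$ scaled to the cell. Then $f_v$ is bounded, has mean zero,
and obeys $|\int f_v\rho|\le C$. The bumps have disjoint supports, so
Eq.\,(\ref{y}) gives
$\int|\sum_vt_v\hat\phi_v|^2/\hat y\le C\xi\sum_vt_v^2$ for real $t_v$. By
duality and Eq.\,(\ref{apriori}),
\[
\sum_v\E\ip{\phi_v}\nu^2\le C\xi\,\E\ip\nu{y\nu}\le CN .
\]
For $f_v$, fix which particles lie in $v$, and let $n_+$ count those that are not
in the constant orbital of $v$. Since $f_v$ has zero expectation in that
orbital, second quantization gives the operator bound
\[
\Big(\sum_if_v(x_i)\Big)^2\le CN_v(n_++1).
\]
By Poincar\'e's inequality, $n_+$ is at most $C\ell^2$ times the kinetic energy
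in $v$. Sectors with $N_v>CM$ are negligible. There are $O(N/M)$ cells, so these
terms add up to at most $CM(\ell^2T+N/M)\le CN$. This proves Eq.\,(\ref{var}).

Put $\varrho_v(X')=N\int_v\Psi(x,X')^2dx$. The symmetric density of
$\mathcal R_v\mathcal P$ is
\[
r_v(X')=\frac{\varrho_v(X')}{N_v(X')+1}.
\]
Let $\Xi$ be $\sqrt{r_{v'}}$ for one fixed cell $v'$, normalized; the
normalization changes it negligibly. On each cell make the successive
replacements
\[
\sqrt N\,\Psi\ \to\ \frac{\sqrt{\varrho_v}}\ell\ \to\
\frac{\sqrt{\bar N_vr_v}}\ell\ \to\ \frac{\sqrt{\bar N_v}}\ell\,\Xi
\ \to\ \sqrt N\,u\,\Xi .
\]
We estimate the squared $L^2$ errors, summed over the cells. The first is at
most $C\ell^2T\le CN/M$, by Poincar\'e's inequality and $\Psi\ge0$. The second is
at most $\sum_v\E(\sqrt{N_v}-\sqrt{\bar N_v})^2\le CN/M$, by Eq.\,(\ref{var}).
The third is at most $N\mu^{-1/3+o(1)}$, by Eq.\,(\ref{palm}). The fourth is
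$O(N/\mu)$, because $|\nabla w|\le C\sqrt\mu$. This proves Eq.\,(\ref{bec}).

Finally, $\int_{\B_\varepsilon}u^2=1-\varepsilon^2$, and $\Psi,u,\Xi$ are
nonnegative. Hence $\ip{u\Xi}\Psi\ge1-\varepsilon^2-o(1)$. The fraction of
particles in $u$ is at least the square of this overlap. As $\varepsilon$ is
arbitrary, the fraction tends to one, which is equivalent to the stated
convergence in trace norm. \qed

\section{Discussion and relation to experiment}

The Gaussian functional of Ref.\,\cite{K}, with zero cutoff, has the minimum
$\mu/\sqrt2$ per particle. Theorem 1 shows that this exceeds the true leading
term by the factor $3/(2\sqrt2)\approx1.06$. The second term of
Eq.\,(\ref{energy}) comes from the dipolar tail. It depends on the shape of the
cloud and is missed by any local-density approximation. The third term comes
from pair correlations and is missed by every product state. Written per
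particle for a uniform charged gas, Eq.\,(\ref{bog}) is
$-4c_Fr_s^{-2/3}\approx-1.29\,r_s^{-2/3}$ Ry, the known Bogoliubov value
\cite{Apaja,ARM}.

Theorem 2 and the bound $\E\sum(U-\mu)_+=O(N\kappa)$ give the mean square
widths $R_x^2/6$ and $R_y^2/6$ to leading order. The aspect ratio of the exact
ground state thus tends to $\lambda$, compared with $\lambda^{1/2}$ for the ideal
gas. This establishes the enhanced anisotropy found variationally in
Ref.\,\cite{K}.

The shape of the cloud says nothing about its coherence, but the momentum
distribution does. Convergence in trace norm implies that the normalized
momentum distribution in the trap is, up to $o(1)$ in $L^1$,
\begin{equation}
\frac{|\hat u(k)|^2}{(2\pi)^2}
=\frac{2R_xR_y}\pi\Big(\frac{\sin p-p\cos p}{p^3}\Big)^2,\qquad
p^2=R_x^2k_x^2+R_y^2k_y^2 .
\end{equation}
Almost all particles therefore lie in an anisotropic peak whose widths are set
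by the inverse radii of the cloud. Keeling, Levitov and Littlewood proposed to
detect such a peak in angle-resolved luminescence \cite{KLL}, which needs no
release from the trap. Here its weight and shape follow from the many-body
Hamiltonian.

Several limitations should be kept in mind. The theorems concern point bosons
at zero temperature. The density grows like $N^{1/2}$, so real excitons
eventually overlap, and the Pauli principle for their constituents then
matters. We have not estimated how large $N$ must be, and we make no
quantitative claim for dilute, strongly correlated samples. The exponent $1/6$
in Eq.\,(\ref{bec}) is the one Bogoliubov theory predicts, but we prove it only
as an upper bound and only in the bulk.

\section{Summary}

We have analysed the exact ground state of trapped bosons with the
indirect-exciton interaction, for arbitrary fixed coupling and anisotropy, in
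the limit of many particles. The state is completely condensed, its order
parameter is the Thomas-Fermi orbital, and its bulk depletion is at most
$N^{-1/6+o(1)}$. Up to $o(N^{1/6})$ per particle, its energy is the sum of a
capacitor term, a dipolar shape term and the planar Foldy term, each with an
explicit coefficient.

\end{document}
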